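\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\bB}{\mathbf B}
\newcommand{\EL}{\operatorname{EL}}
\newcommand{\supp}{\operatorname{supp}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\begin{document}

\title[Regularity of critical points]{Regularity of critical points of higher order variational integrals in critical dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
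We prove interior H\"older continuity for finite energy critical points of dilation invariant elliptic integrals
\[
\int F(x,u,\na u,\dots,\na^ku)\,dx
\]
of every order $k$ in every dimension $n>k$, for maps into an arbitrary closed manifold. The principal part may be any rotation invariant one, or any quadratic one when $n=2k$. This extends Rivi\`ere's solution of Hildebrandt's conjecture to all orders and dimensions. In particular, critical points of the extrinsic and intrinsic energies $\int|\na^ku|^{n/k}$ are continuous. The proof uses no gauge transform and no antisymmetric potential. It rests on an approximate Pohozaev identity for weak solutions and an induction on the energy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A variational integral of order $k$ with $p$-growth is critical when $kp$ equals the dimension $n$ of the domain. Maps of finite energy then just fail to be continuous, and the nonlinear term of the Euler--Lagrange system is merely integrable. For $k=1$ and $n=2$, Morrey \cite{Mo} proved that minimizers are continuous, while Frehse \cite{Fr} found discontinuous solutions of systems with the same growth. Hildebrandt \cite{Hil} conjectured that all critical points are regular if the integral is conformally invariant. H\'elein \cite{Hel} proved this for harmonic maps. Rivi\`ere \cite{Ri} settled the general case by writing the Euler--Lagrange system as $-\Delta u=\Omega\cdot\na u$ with $\Omega$ antisymmetric.

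Higher order problems are well understood along these lines when $p=2$. Biharmonic maps in dimension four were treated by Chang, Wang and Yang \cite{CWY} and Wang \cite{Wa}, and polyharmonic maps in dimension $2k$ by Gastel and Scheven \cite{GS}. Lamm and Rivi\`ere \cite{LR} and de Longueville and Gastel \cite{dLG} proved continuity for linear systems of order $2k$ with an antisymmetric potential. Guo and Xiang \cite{GX}, whose paper is our starting point, obtained H\"older continuity for these systems without a conservation law.

Much less is known when $p=n/k\ne2$, which is the only possibility in odd dimensions. For $k=1$, continuity of weakly $n$-harmonic maps is known for spheres and homogeneous targets \cite{Str,TW}, and for general targets if $u\in W^{n/2,2}$ \cite{MPS} or $\na u\in L^{(n,2)}$ \cite{MS1}. The general case is a long-standing question, see \cite{SS}. Da Lio and Schikorra \cite{DS1,DS2} treated the particular energies $\int|(-\Delta)^{n/(2p)}u|^p$ for sphere targets, and for general targets when $p\le2$. For general targets and $p>2$ they need an extra Lorentz space assumption. Recently Martino and Schikorra \cite{MS2} and Schlagenhauf \cite{Sch} constructed discontinuous solutions of $n$-Laplace systems with antisymmetric $L^n$ potentials. So antisymmetry alone does not give regularity beyond the quadratic case.

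For first order integrals, conformal invariance amounts to invariance under rotations and dilations. This suggests the following form of Hildebrandt's question.

\begin{problem}\label{prob}
Let $1\le k<n$. Consider an elliptic variational integral of order $k$ in dimension $n$ that is invariant under rotations and dilations. Are all its critical points in $W^{k,n/k}$ with values in a closed manifold continuous?
\end{problem}

Our aim is to answer this question. Fix $1\le k<n$, $p=n/k$, and open sets $\Omega\subset\R^n$, $\mathcal U\subset\R^d$. We write $Ju=(u,\na u,\dots,\na^ku)$ and denote the corresponding variable by $\xi=(\xi_0,\dots,\xi_k)$, with $\xi_0\in\mathcal U$. For a Lagrangian $F(x,\xi)$ put $F_j=\partial F/\partial\xi_j$, and call
\[
P_{x,z}(\xi_k)=F(x,z,0,\dots,0,\xi_k)
\]
its principal part. We assume the following.

\begin{itemize}
\item[(F1)] \emph{Dilation invariance.} $F\in C^{1,\tau}_{\rm loc}$ for some $\tau>0$, and
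\[
F(x,\xi_0,\lambda\xi_1,\dots,\lambda^k\xi_k)=\lambda^nF(x,\xi)\qquad\text{for }\lambda>0.
\]
\item[(F2)] \emph{Ellipticity.} With a constant $c>0$ that is locally uniform in $(x,z)$,
\[
\big(DP_{x,z}(\xi_k)-DP_{x,z}(\xi_k')\big)\cdot(\xi_k-\xi_k')\ge c\,(|\xi_k|+|\xi_k'|)^{p-2}|\xi_k-\xi_k'|^2 .
\]
\item[(F3)] \emph{Regular fundamental solutions.} For all $(x,z)$ and $c\in\R^d\setminus\{0\}$, the Euler--Lagrange system of $\int P_{x,z}(\na^k\Ga)\,dy$ has a smooth solution on $\R^n\setminus\{0\}$ of the form
\[
\Ga_{x,z,c}(y)=c\log(1/|y|)+\Ga^0(y/|y|),
\]
depending continuously on $(x,z,c)$ in $C^\infty_{\rm loc}$. The function $F$ is smooth near each point $(x,z,0,\dots,0,\na^k\Ga(y))$. If $p\neq2$, then $\na^k\Ga$ has no zeros.
\end{itemize}

We allow terms of lower weight. Put $\langle\xi\rangle=\sum_{j=1}^k|\xi_j|^{k/j}$ and $g=1+\langle Ju\rangle$. We call $u\in W^{k,p}_{\rm loc}(\Omega,\R^d)$ a \emph{weak solution} if its values lie in a compact subset of $\mathcal U$ and
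\begin{equation}\label{eq}
\int\sigma\cdot J\varphi=\sum_{j=0}^k\int\sigma_j\cdot\na^j\varphi=0\qquad\text{for all }\varphi\in C_c^\infty(\Omega,\R^d),
\end{equation}
where the $\sigma_j$ are measurable and
\begin{equation}\label{err}
|\sigma_j-F_j(x,Ju)|\le Cg^{p-j/k-\tau}.
\end{equation}
Critical points of $\int F(x,Ju)$ correspond to $\sigma_j=F_j(x,Ju)$. We assume neither minimality nor stationarity under variations of the domain. Our main result reads as follows.

\begin{theorem}\label{main}
Under {\rm(F1)--(F3)}, every weak solution is locally H\"older continuous in $\Omega$.
\end{theorem}

Condition (F3) follows from rotation invariance of the principal part, and it always holds in the quadratic case. Thus Problem \ref{prob} has an affirmative answer, in the following form.

\begin{corollary}\label{cor1}
Let $\cN\subset\mathcal U$ be a closed smooth submanifold of $\R^d$, and let $F$ satisfy {\rm(F1)}, {\rm(F2)} and one of the following conditions.
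\begin{itemize}
\item[(a)] For some continuous Riemannian metric on $\Omega$, each $P_{x,z}$ is invariant under the rotations of $T_x\Omega$, and $F$ is smooth near all points with $\xi_1=\dots=\xi_{k-1}=0\ne\xi_k$.
\item[(b)] $n=2k$ and $F$ is smooth.
\end{itemize}
Then every critical point of $\int F(x,Ju)$ in $W^{k,n/k}(\Omega,\cN)$ is locally H\"older continuous.
\end{corollary}

\begin{corollary}\label{cor2}
Let $M$ be a smooth Riemannian manifold of dimension $n>k\ge1$, and let $\cN\subset\R^d$ be a closed smooth submanifold. Every critical point in $W^{k,n/k}(M,\cN)$ of the extrinsic or the intrinsic energy
\[
\int_M|\na^ku|^{n/k},\qquad \int_M|(\na^{u^*T\cN})^{k-1}du|^{n/k}
\]
is locally H\"older continuous.
\end{corollary}

For $k=2$ the intrinsic energy is the $p$-biharmonic energy of Hornung and Moser \cite{HM}. The case $n=2k$ of Corollary \ref{cor2} is due to \cite{Hel,Wa,GS}, and the case $k=1$ is the $n$-harmonic map problem mentioned above. Theorem \ref{main} does not contain the results of \cite{Ri,LR,dLG,GX} on linear systems, since those systems need not be variational.

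Here is the idea of the proof. A singularity can form only if, over a long range of scales, $u$ resembles a fundamental solution with slowly varying flux. At an isolated singularity, the Pohozaev identity keeps the length of the flux almost constant, and this is incompatible with finite energy. This mechanism goes back to the removable singularity theorem of Sacks and Uhlenbeck \cite{SU}. A weak solution, however, is not known to satisfy the Pohozaev identity, and its singular set could be perfect. We show that any flux lost along a range of scales is passed on, with almost no loss, to small balls that each carry at most three quarters of the energy. By induction the flux ends up on balls of arbitrarily small energy, where it is negligible compared with the energy.

Several tools are borrowed. We work slightly below the natural exponent, using the stability theorem of Iwaniec and Sbordone \cite{IS} as in \cite{MPS}. We also use hole filling and the pointwise interpolation argument of Hedberg \cite{Hed}. Our distinction between mass that concentrates at a point and mass that splits is related to Stolyarov's proof of Maz'ya's $\Phi$-inequalities \cite{Sto}.

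Section \ref{sec2} collects notation and auxiliary results. Section \ref{sec3} contains the estimates that involve only one scale. Theorem \ref{main} is proved in Section \ref{sec4}, and Section \ref{sec5} describes what is left open. The corollaries are derived in the appendix.

\section{Preliminaries and auxiliary results}\label{sec2}

\subsection{Notation}
We fix a weak solution $u$ and work near a given point of $\Omega$. We may assume $\tau\le\min\{1,p-1\}$. Constants, including those in $\lesssim$, $\approx$ and $O(\cdot)$, depend only on the data in (F1)--(F3) and \eqref{err}, for $x$ near the given point and $z$ in a compact neighbourhood of the range of $u$. A bound ``in $C^\infty$'' is a bound in each $C^N$, with a constant depending on $N$.

Four small parameters $\beta,\ep,\gamma,m_0$ are fixed in this order, each depending on the data and on the preceding ones. In particular
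\[
\beta\le\frac1{4p},\qquad \ep\le\frac{\beta}{k^2},\qquad q:=p-\ep>1,\qquad \bar q:=\frac{q}{1-\ep}>p .
\]
The exponents $\bar q$ and $q/(p-1)$ are conjugate.

Put $g_-=g-|\na^ku|$. By (F1), (F2) and \eqref{err},
\begin{equation}\label{growth}
|\sigma_j|\lesssim g^{p-j/k},\qquad \sigma_k\cdot\na^ku\ge c|\na^ku|^p-Cg_-^{p-1}|\na^ku| .
\end{equation}
Sobolev's inequality gives $g\in L^p_{\rm loc}$. Hence \eqref{eq} holds for all compactly supported $\varphi\in W^{k,p}\cap L^\infty$.

Choose a nondecreasing function $\omega\ge1$, tending to infinity, such that $g^p\omega(g)$ is integrable near the given point. No constant will depend on $\omega$. Define
\[
\nu=g^p\omega(g)\,dx,\qquad \mu=-\sigma_0\,dx .
\]
For a scalar function $\psi$ we write $\nu(\psi)\in\R$ and $\mu(\psi)\in\R^d$ for its integrals. Fix a ball $\bB$ of radius at most $1$ about the given point with $\nu(\bB)\le m_0$. All balls and annuli below lie in $\bB$.

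Let $V$ be a ball of radius $r$, or an annulus of outer radius $r$ with a fixed ratio of radii. We use the scale invariant quantities
\[
b(V)=\Big(r^{-k\ep}\int_Vg^q\Big)^{1/q},\qquad
\|\varphi\|_V=\sum_{j=0}^kr^j\sup_V|\na^j\varphi|,
\]
\[
[\varphi]_V=\sum_{j=0}^kr^j\Big(\fint_V|\na^j\varphi|^q\Big)^{1/q}.
\]
If $u_V$ is the mean of $u$ on $V$, and $V'\subset V$ has radius $r'$, then
\begin{equation}\label{basic}
r^k\lesssim b(V)\lesssim\nu(V)^{1/p},\quad [u-u_V]_V\lesssim b(V)^{1/k},\quad b(V')\le(r/r')^{k\ep/q}b(V).
\end{equation}
In particular $b(V)$ is always small.

We often rescale a set of size $r$ to unit size. This multiplies $g$ by $r^k$ and $\sigma_j$ by $r^{n-j}$, and it preserves $\mu$, $\nu$ and $b$. The constant $1$ in $g$ becomes $r^k$, and the right side of \eqref{err} gains a factor $r^{k\tau}$.

\subsection{Sobolev type estimates}
Put $[J,\psi]\varphi=J(\psi\varphi)-\psi J\varphi$. The $j$-th component of this expression contains only derivatives of $\varphi$ of order less than $j$.

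\begin{lemma}\label{sob}
For a smooth scalar function $\psi$,
\begin{equation}\label{comm}
\int_V|\sigma\cdot[J,\psi]\varphi|\lesssim b(V)^{p-1}\|\psi\|_V[\varphi]_V .
\end{equation}
If $V$ has unit size and $1\le j<k$, then
\begin{equation}\label{low}
\big\||\na^jw|^{k/j}\big\|_{L^q(V)}\lesssim\|w\|_{W^{k,q}(V)}\|w\|_{W^{k,p}(V)}^{k/j-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $V$ have unit size. For $j\ge1$, the norm of $\sigma_j$ in $L^{q/(p-j/k)}$ is $O(b(V)^{p-1})$. As $\ep\to0$, the conjugate exponent tends to $n/j$, while the Sobolev exponent of $\na^{j-1}\varphi$ tends to $n/(j-1)$. This gives \eqref{comm}. For \eqref{low}, use H\"older's inequality and the embedding $W^{k,s}\subset W^{j,kq/j}$, where $\frac1s=\frac jk\cdot\frac1q+(1-\frac jk)\frac1p$.
\end{proof}

Let $\psi$ have compact support and let $e$ be a constant vector. By \eqref{eq} and \eqref{comm},
\begin{equation}\label{charge}
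\int\sigma\cdot[J,\psi]e=e\cdot\mu(\psi),\qquad |\mu(\psi)|\lesssim b(V)^{p-1}\|\psi\|_V\quad\text{if }\supp\na\psi\subset\overline V .
\end{equation}

\begin{lemma}\label{hed}
Suppose that $[w]_{B(y,1)}\lesssim1$ and
\[
\rho^{-k\ep}\int_{B(y,\rho)}|\na^kw|^q\lesssim\rho^{\beta q}\qquad\text{for }\rho_0<\rho\le1 .
\]
If $\rho_0>0$, then
\[
[w]_{B(y,\rho_0)}\lesssim1,\qquad \int_{B(y,\rho_0)}(1+|Jw|)^q\lesssim\rho_0^{\beta(p-1)} .
\]
If $\rho_0=0$, $y$ is a Lebesgue point of $Jw$, and $h\ge\sup_{\rho\le1}\fint_{B(y,\rho)}|\na^kw|$, then
\[
|w(y)|\lesssim1,\qquad |\na^jw(y)|^{n/j}\lesssim1+h^q\quad(1\le j<k).
\]
\end{lemma}

\begin{proof}
Let $\Pi_\rho$ be the averaged Taylor polynomial of degree $k-1$ of $w$ on $B(y,\rho)$. Poincar\'e's inequality gives
\[
|\na^j(\Pi_{\rho/2}-\Pi_{\rho})(y)|\lesssim\rho^{k-j}\fint_{B(y,\rho)}|\na^kw|\lesssim\rho^{\beta-j}.
\]
Summing over dyadic $\rho$ yields $\rho^j|\na^j\Pi_\rho(y)|\lesssim1$. This implies the first assertion and the bound for $w(y)$. For $1\le j<k$ we get
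\[
|\na^jw(y)|\lesssim1+\sum_\rho\min\{\rho^{\beta-j},\rho^{k-j}h\}\lesssim1+h^{\frac{j-\beta}{k-\beta}} .
\]
Finally, $\frac nj\cdot\frac{j-\beta}{k-\beta}\le p(1-\beta/k^2)\le q$.
\end{proof}

\begin{proposition}[{\cite[Theorem 4]{IS}}]\label{isprop}
Let $\mathcal T$ be a linear operator that is bounded on the vector valued space $L^s(\R^n)$ for all $s$ near $p$. There is a constant $C$ such that, for all small $\ep$ and all $f\in L^q$ with $\mathcal Tf=f$,
\[
\big\|\mathcal T(|f|^{-\ep}f)-|f|^{-\ep}f\big\|_{L^{\bar q}}\le C\ep\|f\|_{L^q}^{1-\ep}.
\]
\end{proposition}

We shall apply this to the orthogonal projection onto $k$-th gradients, which is a Mikhlin multiplier.

\subsection{Flux and the Pohozaev identity}
Fix a smooth, radial, nonincreasing function $\zeta$ that equals $1$ on $B(0,\frac12)$ and has compact support in $B(0,1)$. Put $\zeta_t=\zeta(2^t\,\cdot)$ and $\zeta_{s,t}=\zeta_s-\zeta_t$.

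Fix $(x,z)$ and write $P=P_{x,z}$ and $\Ga_c=\Ga_{x,z,c}$. We may assume $\Ga_{\lambda c}=\lambda\Ga_c$ for $\lambda\ge0$. Define
\[
f(c)=\inf_{\phi}\int_{S^{n-1}}P\big(\na^k(c\log\tfrac1{|y|}+\phi)\big),
\]
where $\phi$ ranges over smooth maps that are homogeneous of degree $0$. The function $f$ is convex and positively $p$-homogeneous. The $k$-th radial derivative does not depend on $\phi$, so $f(c)\approx|c|^p$. Hence
\[
|c|_{x,z}=(pf(c))^{1/p},\qquad |\pi|^*_{x,z}=\sup\{\pi\cdot c:|c|_{x,z}=1\}
\]
are sublinear functions comparable to the Euclidean norm. They need not be even. If $(x,z)$ moves by a small distance $\delta$, they change by a factor $1+O(\delta)$, because $P$ does. For a ball $B$ with centre $x$ we write $|\cdot|_B$ and $|\cdot|_B^*$ for the choice $z=u_B$.

The field $DP(\na^k\Ga_c)$ is homogeneous of degree $k-n$. Testing the equation for $\Ga_c$ with $\zeta_{0,1}\phi$ therefore gives $\int_{S^{n-1}}DP(\na^k\Ga_c)\cdot\na^k\phi=0$. So $\Ga_c$ attains $f(c)$. Define its \emph{flux} $\pi(c)$ by
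\[
\pi(c)\cdot e=\int DP(\na^k\Ga_c)\cdot\na^k(\zeta_te)=\int_{S^{n-1}}DP(\na^k\Ga_c)\cdot\na^k\big(e\log\tfrac1{|y|}\big).
\]
The second equality follows by integrating in $\log|y|$. Convexity gives $f(c+e)\ge f(c)+\pi(c)\cdot e$. The competitor $\Ga_c+e\log\frac1{|y|}$ gives the reverse inequality up to $o(|e|)$. Thus $\pi=Df$. It follows that $\pi$ maps $\R^d$ onto itself and
\begin{equation}\label{dual}
\pi(c)\cdot c=|c|_{x,z}^p,\qquad|\pi(c)|^*_{x,z}=|c|_{x,z}^{p-1}.
\end{equation}

Now freeze the first argument of $F$ at a point $x_*$, and write $F_\xi=(F_0,\dots,F_k)$. For a smooth map $U$ on an annulus about the origin, put $\dot U=-y\cdot\na U$ and
\[
H_t(U)=\int\Big(F_\xi(x_*,JU)\cdot[J,\zeta_t]\dot U-F(x_*,JU)\,\dot\zeta_t\Big).
\]
By (F1), $\int\zeta_{t,t+1}F(x_*,J(U(\lambda\,\cdot)))=\int\zeta_{t,t+1}(\cdot/\lambda)F(x_*,JU)$. Differentiating at $\lambda=1$ gives the Pohozaev identity
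\begin{equation}\label{poh}
\int F_\xi(x_*,JU)\cdot J(\zeta_{t,t+1}\dot U)=H_t(U)-H_{t+1}(U).
\end{equation}
If $F$ is replaced by $P$ and $U$ by $\Ga_c$, then $\dot U=c$, and with $p'=p/(p-1)$ we get
\begin{equation}\label{Hgamma}
H_t=\pi(c)\cdot c-f(c)=|c|_{x,z}^p/p' .
\end{equation}

\section{Warm up: estimates on a single scale}\label{sec3}

Let $\cA(B)$ be the set of $\psi\in C_c^\infty(B)$ with $0\le\psi\le1$ and $\|\psi\|_B\le K_0$, where $K_0=K_0(n,k)$ is large. For $0<m\le m_0$, let $\La(m)$ be the least $\La\ge0$ such that
\begin{equation}\label{defLa}
|\mu(\psi)|_B^*\le\La\,\nu(\psi)+b(2B)^{p-1+\gamma}
\end{equation}
for all balls $B$ with $2B\subset\bB$ and $\nu(2B)\le m$, and all $\psi\in\cA(B)$. This function of $m$ is finite and nondecreasing. We shall prove that it vanishes.

\begin{lemma}\label{zero}
$\La(m)\to0$ as $m\to0$.
\end{lemma}

\begin{proof}
For every $\lambda\ge1$ we have $|\mu(\psi)|_B^*\le C\lambda^p|B|+C\nu(\psi)/\omega(\lambda)$. By \eqref{basic}, $|B|\lesssim b(2B)^p\lesssim m$. So the first term is at most $b(2B)^{p-1+\gamma}$ once $m$ is small in terms of $\lambda$.
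\end{proof}

From now on we fix $m\le m_0$ and write
\[
\La=\La(m),\qquad \La_1=\La(3m/4)+Cm^{\gamma/p}\La .
\]
The constant $C$ in $\La_1$ will be enlarged a fixed number of times.

\subsection{A decay estimate}

\begin{lemma}\label{decay}
There is $\theta\in(0,\frac14)$ such that every ball $B$ with $\nu(B)\le m$ satisfies
\[
b(\theta B)\le\tfrac12\theta^\beta b(B)+C\big(\La\nu(B)\big)^{1/(p-1)} .
\]
\end{lemma}

\begin{proof}
Rescale $B$ to the unit ball $B_1$ and write $b=b(B)$.

\textbf{Step 1.} We show that for $\varphi\in W_0^{k,\bar q}(B_{1/2})$ with $\|\na^k\varphi\|_{L^{\bar q}}=1$,
\begin{equation}\label{Z}
\Big|\int\sigma_k\cdot\na^k\varphi\Big|\le Z^{p-1}:=C\big(\La\nu(B)+m^{\gamma/p}b^{p-1}\big).
\end{equation}
For $1\le j<k$, the inequalities of H\"older and Sobolev give
\[
\int|\sigma_j||\na^j\varphi|\lesssim\|g\|_{L^q}^{p-1}\|g\|_{L^p}^{1-j/k}\lesssim m^{1/n}b^{p-1}.
\]
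By \eqref{eq} it remains to bound $\int\varphi\cdot d\mu$.

Use a mollifier with vanishing moments to write $\varphi=\sum_\ell\varphi_\ell$, over dyadic $\ell\le1/100$, with $\|\na^j\varphi_\ell\|_{L^{\bar q}}\lesssim\ell^{k-j}$ for each $j$. The series converges uniformly. Split $\varphi_\ell=\sum_Q\varphi_Q$ by a partition of unity on balls $Q$ of radius $\ell$ with bounded overlap. The numbers $c_Q=\|\varphi_Q\|_Q$ satisfy
\[
\Big(\sum_Qc_Q^{\bar q}\Big)^{1/\bar q}\lesssim\ell^{k-n/\bar q}=\ell^{k\ep(p-1)/q}.
\]
Each component of $\varphi_Q$ is $Cc_Q$ times a difference of two members of $\cA(2Q)$. Hence
\[
\Big|\int\varphi_Q\cdot d\mu\Big|\lesssim c_Q\La\nu(2Q)+c_Q\,b(4Q)^{p-1+\gamma}.
\]
Summed over $Q$ and $\ell$, the first terms give $O(\La\nu(B))$.

For the second terms put $Y=b\,\ell^{-k\ep/q}$. Then $\sum_Qb(4Q)^q\lesssim Y^q$ and $\sum_Qb(4Q)^p\lesssim m$. With $\gamma'=\gamma q/(p-1)\le\ep$, interpolation gives
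\[
\sum_Qb(4Q)^{q+\gamma'}\lesssim Y^q\min\{Y,(m/Y^q)^{1/\ep}\}^{\gamma'} .
\]
By H\"older's inequality,
\[
\sum_Qc_Q\,b(4Q)^{p-1+\gamma}\lesssim b^{p-1}\min\{Y,(m/Y^q)^{1/\ep}\}^{\gamma}.
\]
As $\ell$ varies, $Y$ runs through a geometric progression. The two entries of the minimum agree at $Y=m^{1/p}$. So the sum over $\ell$ is $O(m^{\gamma/p}b^{p-1})$, and \eqref{Z} follows.

\textbf{Step 2.} Let $\rho\le\frac14$ and $I(\rho)=\int_{B_\rho}g^q$. Subtract a polynomial from $u$ and cut off. This gives $w$ with $\na^kw=\na^ku$ on $B_\rho$ and $\|\na^kw\|_{L^q}^q\lesssim I(2\rho)$. Apply Proposition \ref{isprop} to $\na^kw$, and treat the resulting potential in the same way. We obtain $\varphi\in W_0^{k,\bar q}(B_{2\rho})$ with
\[
\|\na^k\varphi\|_{L^{\bar q}}\lesssim I(2\rho)^{1/\bar q},\qquad
\big\|\na^k\varphi-|\na^ku|^{-\ep}\na^ku\big\|_{L^{\bar q}(B_\rho)}\lesssim\ep I(2\rho)^{1/\bar q}.
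\]
By \eqref{growth} and \eqref{Z}, the integral $\int_{B_\rho}|\na^ku|^q$ is at most
\[
C\Big(Z^{p-1}+\|g\|_{L^q(B_{2\rho}\setminus B_\rho)}^{p-1}+\ep\|g\|^{p-1}_{L^q(B_\rho)}+\|g_-\|^{p-1}_{L^q(B_\rho)}\Big)I(2\rho)^{1/\bar q}.
\]
For small $\ep$, Young's inequality now gives
\[
I(\rho)\le C_1\Big(I(2\rho)-I(\rho)+Z^q+\int_{B_\rho}g_-^q\Big),
\]
with $C_1$ independent of $\beta$ and $\ep$.

Let $\Pi$ be the averaged Taylor polynomial of $u$ on $B_1$. Then $|\na^j\Pi|\lesssim b^{j/k}$ for $j\ge1$. Applying \eqref{low} to $u-\Pi$, we get
\[
\int_{B_\rho}g_-^q\lesssim(\rho^n+m^{q/n})b^q\lesssim\rho^nb^q+Z^q .
\]
We fill the hole and iterate. This yields $I(\rho)\lesssim\rho^\alpha b^q+Z^q$, where $\alpha\in(0,1)$ depends only on $C_1$. We now fix $\beta=\alpha/(4p)$. Then $\alpha-k\ep>\beta q$. The lemma follows by choosing first $\theta$ and then $m_0$ small.
\end{proof}

\subsection{Exceptional balls}
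The next lemma cuts out the places where $b$ fails to decay.

\begin{lemma}\label{exc}
Let $E$ be a set. Suppose that for each $y\in E$ we are given $R(y),A(y)>0$ with $B(y,R(y))\subset\bB$ and
\[
\nu(B(y,R(y)))\le3m/4,\qquad A(y)\ge C_2\,b(B(y,R(y))),
\]
where $C_2$ is a large constant. Then there are at most countably many balls $E_i=B(y_i,\rho_iR(y_i))$, with $y_i\in E$ and $\rho_i\le\frac14$, and functions $\psi_i\in\cA(E_i)$. The balls $\frac1{10}E_i$ are disjoint, $\chi:=1-\sum\psi_i$ takes values in $[0,1]$, and the following hold with $b_i=A(y_i)\rho_i^\beta$.
\begin{itemize}
\item[(a)] The bound $b(B(y,\rho R(y)))\le A(y)\rho^\beta$ holds for $y=y_i$ and $\rho_i/10\le\rho\le1$. It holds for all $\rho\le1$ if $y\in E$ and $\chi(y)\ne0$.
\item[(b)] $b(\frac1{10}E_i)\approx b(2E_i)\approx b_i$ and $b_i^{p-1}\lesssim\La\nu(\frac1{10}E_i)$.
\item[(c)] For every continuous function $\psi\ge0$,
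\[
\sum_i(\inf_{E_i}\psi)\,b_i^{p-1}\lesssim\La\nu(\psi),\qquad\sum_i(\inf_{E_i}\psi)\,|\mu(\psi_i)|^*_{E_i}\le\La_1\nu(\psi).
\]
\item[(d)] For every compactly supported $\varphi\in W^{k,p}\cap L^\infty$,
\[
\int\chi\,\sigma\cdot J\varphi=\sum_i\int\sigma\cdot[J,\psi_i]\varphi=O\Big(\sum_ib_i^{p-1}[\varphi]_{E_i}\Big).
\]
\end{itemize}
\end{lemma}

We call $y\in E$ \emph{good} if $\chi(y)\ne0$. By (a), Lemma \ref{hed} is available at good points and on the balls $E_i$.

\begin{proof}
Let $\rho(y)\ge0$ be the least number such that the bound in (a) holds on $(\rho(y),1]$. By \eqref{basic}, $\rho(y)\le\theta/40$ if $C_2$ is large. If $\rho(y)>0$, then equality holds at $\rho(y)$. In that case the ball $B_y=B(y,\rho(y)R(y)/\theta)$ satisfies $b(\theta B_y)\ge\theta^\beta b(B_y)$, and Lemma \ref{decay} gives $b(\theta B_y)^{p-1}\lesssim\La\nu(B_y)$.

By Vitali's lemma there are disjoint balls $B_{y_i}$ such that the $5B_{y_i}$ cover $\{\rho(y)>0\}$. Order them by decreasing radius and put $E_i=10B_{y_i}$. Let $\chi_i$ be the copy of $\zeta$ adapted to $E_i$, and set
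\[
\psi_i=\chi_i\prod_{i'<i}(1-\chi_{i'}),\qquad\text{so that}\qquad\chi=\prod_i(1-\chi_i).
\]
A point lies in at most $C(n)$ of the balls $E_i$ with radius in a given dyadic range. Summing geometric series, we find $\|\psi_i\|_{E_i}\le K_0$. This proves (a) and (b).

The first part of (c) follows from (b) and disjointness. For the second, apply \eqref{defLa} to $E_i$ with $\La(3m/4)$, and use $b_i^\gamma\lesssim m^{\gamma/p}$. For (d), apply \eqref{eq} to $\varphi$ and to each $\psi_i\varphi$, and then use \eqref{comm}.
\end{proof}

\subsection{The case in which the energy does not concentrate}

\begin{lemma}\label{short}
Let $B$ have radius $r$, with $\nu(2B)\le m$. Let $0\le\psi\in C_c^\infty(B)$ with $\|\psi\|_B\lesssim1$. If $\nu(B(y,r/100))\le3m/4$ for all $y\in\supp\psi$, then
\[
|\mu(\psi)|_B^*\le\La_1\nu(\psi)+C\,b(2B)^{p-1+\frac1{4n}} .
\]
\end{lemma}

\begin{proof}
Rescale to $r=1$ and put $b=b(2B)$. Apply Lemma \ref{exc} with $E=\supp\psi$, $R=1/100$ and $A=b^{1-1/(2p)}$. By (b) and disjointness, $\sum A^q\rho_i^{\beta q+k\ep}\lesssim b^q$. Since $\beta q+k\ep\le1$, this gives
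\begin{equation}\label{dipole}
\sum_i\rho_ib_i^{p-1}\lesssim A^{p-1}(b/A)^q\le b^{p-1+\frac1{4n}} .
\end{equation}

Let $\Pi$ be the averaged Taylor polynomial of $u$ on $2B$. Apply Lemma \ref{hed} to $(u-\Pi)/A$, and use the maximal theorem in $L^q$. We find that $|u-u_B|\lesssim A^{1/k}$ at almost every good point, and that
\[
[u-u_B]_{E_i}\lesssim A^{1/k},\qquad\int\chi\psi g_-^p\lesssim A^p .
\]
By \eqref{growth}, $\sigma\cdot J(u-u_B)\ge cg^p-Cg_-^p$ at good points. Put $\psi_i^-=\inf_{E_i}\psi$. We use (d) with $\varphi=\psi(u-u_B)$, together with \eqref{comm}, to get
\[
\int\chi\psi g^p\lesssim A^p+b^{p-1+1/k}+A^{1/k}\sum_i(\psi_i^-+\rho_i)b_i^{p-1}.
\]
On the other hand, \eqref{charge} gives
\[
\mu(\psi)=\mu(\chi\psi)+\sum_i\big(\psi_i^-\mu(\psi_i)+O(\rho_ib_i^{p-1})\big),
\]
and $|\mu(\psi_i)|_B^*\le|\mu(\psi_i)|_{E_i}^*+CA^{1/k}b_i^{p-1}$. The claim follows from (c) and \eqref{dipole}, because $|\mu(\chi\psi)|\lesssim\int\chi\psi g^p$, $A^p=b^{p-1/2}$ and $A^{1/k}\lesssim m^{\gamma/p}$.
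\end{proof}

\section{Estimates across many scales}\label{sec4}

The main step is to remove the non-concentration hypothesis from Lemma \ref{short}.

\begin{lemma}\label{key}
For $0<m\le m_0$ we have $(1-Cm^{\gamma/p})\La(m)\le\La(3m/4)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{key} with $m=(3/4)^jm_0$ for $j\ge0$. The product of the factors $1-Cm^{\gamma/p}$ is positive. Hence $\La(m_0)=0$ by Lemma \ref{zero}. Lemma \ref{decay} then gives $b(B(y,\rho))\le C(\bB)\rho^\beta$ for $y\in\frac12\bB$ and small $\rho$. Since $|\na u|^k\le g$, Morrey's Dirichlet growth theorem shows that $u\in C^{0,\beta/k}$ near the centre of $\bB$.
\end{proof}

The rest of this section is the proof of Lemma \ref{key}.

\subsection{Reduction to a chain of annuli}
Let $\nu(2B)\le m$ and $\psi\in\cA(B)$. Rescale $B$ to radius $1$ and put $b=b(2B)$. If $\La\nu(\psi)\ge2|\mu(\psi)|_B^*$, then \eqref{defLa} holds with $\La/2$. Otherwise \eqref{charge} gives
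\begin{equation}\label{wlog}
\La\nu(\psi)\lesssim b^{p-1}.
\end{equation}
Under this assumption we shall prove
\begin{equation}\label{goal}
|\mu(\psi)|_B^*\le\La_1\nu(\psi)+b^{p-1+\gamma}.
\end{equation}
It then follows that $\La\le\max\{\La/2,\La_1\}$, which is Lemma \ref{key}.

By Lemma \ref{short} we may assume that some ball of radius $1/100$ centred in $B$ has $\nu$-measure greater than $3m/4$. Let $T_*\ge6$ be the largest integer such that $\nu(B(x_*,2^{-T_*}))>3m/4$ for some $x_*\in B$. Take this $x_*$ as the origin and put
\[
D_t=B(0,2^{-t}),\qquad S_t=D_t\setminus D_{t+1},\qquad Q_t=|\mu(\psi\zeta_t)|^*_{D_t}.
\]
For $t=0$ we use instead $D_0=B$ and $\zeta_0=1$. So $Q_0$ is the left side of \eqref{goal}.

A ball in $2B$ that misses $D_{T_*}$ has measure at most $m/4$. Hence Lemma \ref{short} applies to $\psi\zeta_{t,t+1}$ for $t<T_*-3$. The norms attached to $D_t$ and $D_{t+1}$ differ by a factor $1+O(b(2D_t)^{1/k})$. Therefore
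\begin{equation}\label{step}
Q_t\le Q_{t+1}+\La_1\nu(\psi\zeta_{t,t+1})+C\,b(2D_t)^{p-1+\frac1{4n}} .
\end{equation}
Let $T$ be the first $t\le T_*-3$ with $Q_t\le\frac12b^{p-1+\gamma}$. If there is none, let $T=T_*-3$; then Lemma \ref{short} applies to $\psi\zeta_T$, by the maximality of $T_*$. In both cases
\begin{equation}\label{last}
Q_T\le\La_1\nu(\psi\zeta_T)+\tfrac12b^{p-1+\gamma}+C\,b(2D_T)^{p-1+\frac1{4n}} .
\end{equation}
The difficulty is that $T$ may be too large for us to add up the errors in \eqref{step}.

Define $A$ by $A^{p-1}=b^{p-1-4\gamma}$, and put $t_0=\lceil7\gamma\log_2(1/b)\rceil$. By \eqref{basic}, $b(2D_t)^{p-1}\lesssim b^{p-1-2\gamma}$ for $t\le t_0$. If $T\le t_0$, then \eqref{goal} follows from \eqref{step} and \eqref{last}. So let $T>t_0$. By \eqref{charge},
\[
\tfrac12b^{p-1+\gamma}<Q_{t_0}\lesssim(\psi(0)+2^{-t_0})\,b^{p-1-2\gamma}.
\]
Hence $\psi\gtrsim b^{3\gamma}$ on $2D_{t_0}$, and \eqref{wlog} gives $\La\nu(2D_{t_0})\lesssim b^{p-1-3\gamma}$. Iterating Lemma \ref{decay} from $2D_{t_0}$, we obtain
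\begin{equation}\label{upper}
\La\nu(2D_{t_0})\le A^{p-1},\qquad b(2D_t)\le A\quad\text{for all }t .
\end{equation}
Put $\mu_t=\mu(\zeta_t)$. For $t_0\le t<T$ it follows that
\begin{equation}\label{lower}
Q_t=\psi(0)|\mu_t|^*_{D_t}+O(2^{-t}A^{p-1}),\qquad b^{5\gamma}A^{p-1}\lesssim|\mu_t|\lesssim b(S_t)^{p-1}\lesssim A^{p-1}.
\end{equation}

We apply Lemma \ref{exc} once, with $E=D_{t_0+1}\setminus D_T$, $R(y)=|y|/2$ and
\[
A(y)=A_l:=C\,b(S_{l-1}\cup S_l\cup S_{l+1})\qquad\text{for }y\in S_l .
\]
This is allowed because the balls $B(y,|y|/2)$ miss $D_{T_*}$. From now on $E_i$, $\psi_i$ and $\chi$ refer to this family. Put
\[
\eta_l=\sum_{y_i\in S_l}\rho_i^{\beta(p-1)},\qquad\text{so that}\qquad A_l^{p-1}\eta_l=\sum_{y_i\in S_l}b_i^{p-1}.
\]

We need two lengths. Set
\[
\kappa=(p+2)^{-2},\quad L_2=\lfloor b^{-\tau/(100n)}\rfloor,\quad L_1=\lfloor L_2^{\kappa/32}\rfloor,\quad\delta_1=L_1^{-\kappa/4},\quad\delta_2=L_2^{-\kappa/4}.
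\]
The exponents here do not involve $\gamma$. So we may take $\gamma$ so small that
\begin{equation}\label{gamma}
A\le b^{1/2},\qquad\delta_1\le b^{6\gamma p'} .
\end{equation}
For $L\in\{L_1,L_2\}$, we call an integer $t$ \emph{$L$-quiet} if
\[
t_0+5L\le t\le T-5L\quad\text{and}\quad\La\nu(D_{t-5L}\setminus D_{t+5L})\le L^{-3}A^{p-1}.
\]
By \eqref{upper}, only $O(L^4)$ integers in $[0,T]$ are not $L$-quiet. If $t$ is $L$-quiet, then Lemma \ref{exc}(b) and \eqref{lower} give
\begin{equation}\label{quiet}
\sum_{|l-t|\le4L}\eta_l\lesssim L^{-2}.
\end{equation}

We also record what happens when the coefficients are frozen. Rescale $S_l$, with $l\ge L_1$, to unit size. Write $u=z'+a\tilde u$, where $z'$ is constant and $b^2\le a\lesssim A$. Put $\tilde\sigma=a^{1-p}\sigma$, $\tilde g=1+\langle J\tilde u\rangle$ and
\begin{align*}
G(\xi)&=a^{-p}F(x_*,z'+a\xi_0,a\xi_1,\dots,a\xi_k)\\
&=F(x_*,z'+a\xi_0,a^{1-1/k}\xi_1,\dots,a^{1/k}\xi_{k-1},\xi_k).
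\end{align*}
The original radius $r$ of $S_l$ is at most $2^{-L_1}$, so $(r/a)^\tau\le a^p$. Thus (F1) and \eqref{err} give, for $z$ near the range of $u$,
\begin{equation}\label{freeze}
\begin{gathered}
|\tilde\sigma_j-G_j(J\tilde u)|\lesssim a^{p+1-j/k}\tilde g^{p-j/k},\qquad|G_j(J\tilde u)|\lesssim a^{1-j/k}\tilde g^{p-j/k},\\
|G_k(J\tilde u)-DP_{x_*,z}(\na^k\tilde u)|\lesssim(|u-z|^\tau+a^{\tau/k})\,\tilde g^{p-1}.
\end{gathered}
\end{equation}

\subsection{Approximation by a fundamental solution}
For a quiet $t$ let $z_t=u_{S_t}$. Let $\Ga_t=\Ga_{x_*,z_t,c_t}$ be a fundamental solution with flux $\mu_t$, and put $a_t=|c_t|_{x_*,z_t}$. By \eqref{dual}, $a_t^{p-1}=|\mu_t|^*_{x_*,z_t}$. Write $W_t=D_{t-10}\setminus D_{t+10}$.

\begin{lemma}\label{frozen}
If $t$ is $L$-quiet, there is a constant $z_t'=z_t+O(A)$ such that
\[
[u-z_t'-\Ga_t(2^t\,\cdot)]_{W_t}\lesssim AL^{-\kappa}.
\]
\end{lemma}

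\begin{proof}
Put $w=(u-z_t-\Ga_t(2^t\,\cdot))/A$. Let $\bar w_l$ be its mean on $W_l$, and set
\[
X_l=[w-\bar w_l]_{W_l},\qquad Y_l=2^{-lk}\Big(\fint_{S_l}|\na^kw|^q\Big)^{1/q}\lesssim1 .
\]

\textbf{Step 1.} \emph{Lower derivatives.} On $S_l\cup S_{l+1}$, Poincar\'e's inequality approximates $w$ by a polynomial of degree less than $k$, with error $O(Y_l+Y_{l+1})$. Consecutive polynomials differ by $O(Y_{l-1}+Y_l+Y_{l+1})$. Passing to the next annulus reduces the size of a nonconstant monomial by at least one half. Starting $L$ annuli further out with the crude bound $O(1/A)$, we get
\begin{equation}\label{hardy}
X_l\lesssim\sum_{j=-10}^L2^{-j}Y_{l-j}+L^{-2}\qquad(|l-t|\le3L+2).
\end{equation}
In particular $X_l\lesssim1$ and $|\bar w_l|\lesssim L$.

Rescale $S_l$ to unit size and apply Lemma \ref{hed} to $w-\bar w_l$. We obtain $[w]_{E_i}\lesssim L$ for the balls meeting $S_l$, and
\begin{equation}\label{junk}
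\int_{S_l}(1-\chi)(1+|\na^kw|)^q\lesssim\eta_{l-1}+\eta_l+\eta_{l+1}.
\end{equation}
At good points we have $|w|\lesssim L$ and $\langle Jw\rangle^p\lesssim1+|\na^kw|^p+h^q$, where $h$ is a local maximal function of $\na^kw$ and $\int_{S_l}h^q\lesssim1$.

\textbf{Step 2.} \emph{An energy inequality.} Put $\tilde\sigma=A^{1-p}\sigma$ and
\[
\sigma^\Ga=A^{1-p}(0,\dots,0,DP_{x_*,z_t}(\na^k\Ga_t)).
\]
On each rescaled annulus put $\Theta=\min\{|\na^kw|^p,|\na^kw|^{p+2}\}$. We use (F2) and \eqref{freeze} with $a=A$. Since $(AL)^\tau+A^{\tau/k}\lesssim L^{-3}$, we get at good points
\begin{equation}\label{mono}
(\tilde\sigma-\sigma^\Ga)\cdot Jw\ge c\,\Theta-CL^{-2}(1+h^q).
\end{equation}
Let $t-3L\le s<t<s'\le t+3L$ and $\phi=\zeta_{s,s'}$. Put $\mathcal V=\sum_l\int_{S_l}\phi\chi\Theta$, with each integral taken after rescaling. Since $\int\sigma^\Ga\cdot J(\phi w)=0$,
\begin{align*}
\int\phi\chi(\tilde\sigma-\sigma^\Ga)\cdot Jw={}&\int\chi\tilde\sigma\cdot J(\phi w)+\int\phi(1-\chi)\sigma^\Ga\cdot Jw\\
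&-\int(\chi\tilde\sigma-\sigma^\Ga)\cdot[J,\phi]w .
\end{align*}
By \eqref{mono}, the left side is at least $c\mathcal V-C/L$. The first two terms on the right are $O(1/L)$, by Lemma \ref{exc}(d), \eqref{junk} and \eqref{quiet}.

The last integrand is supported in $S_s\cup S_{s'}$. On $S_s$ write $w=(w-\bar w_s)+\bar w_s$. The first part contributes $O(X_s)$, by \eqref{comm}. By \eqref{charge} and the choice of the flux of $\Ga_t$, the constant part contributes
\[
\bar w_s\cdot\big(A^{1-p}(\mu_s-\mu_t)+O(L^{-2})\big).
\]
Here the error comes from the integrals of $|\tilde\sigma_j|$, $j\ge1$, over the balls $E_i$. Moreover,
\[
|\mu_s-\mu_t|\le\int\phi\chi|\sigma_0|+\sum_i|\mu(\psi_i\zeta_{s,t})|\lesssim A^p(L+\mathcal V)+A^{p-1}L^{-2}.
\]
The annulus $S_{s'}$ is treated in the same way. Since $A\le L^{-3}$, we can absorb the term containing $\mathcal V$ and get $\mathcal V\lesssim X_s+X_{s'}+1/L$. By H\"older's inequality, \eqref{junk} and $Y_l\lesssim1$, this gives
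\begin{equation}\label{pass}
\sum_{s<l<s'}Y_l^{p+2}\lesssim X_s+X_{s'}+1/L .
\end{equation}

\textbf{Step 3.} Take first $s=t-3L$ and $s'=t+3L$. Then \eqref{pass} and \eqref{hardy} give $\sum_{|l-t|<2L}X_l^{p+2}\lesssim1$. So there are $s\in(t-2L,t-L)$ and $s'\in(t+L,t+2L)$ with $X_s+X_{s'}\lesssim L^{-1/(p+2)}$. For this pair, \eqref{pass} gives $Y_l\lesssim L^{-\kappa}$ whenever $|l-t|\le L$. By \eqref{hardy}, $X_t\lesssim L^{-\kappa}$. Since $\bar w_t=O(1)$, we may take $z_t'=z_t+A\bar w_t$.
\end{proof}

\subsection{Approximation by a smooth almost-solution}
The error in Lemma \ref{frozen} cannot be summed over $t$. We now replace it by an error that is linear in the $\eta_l$.

Let $t$ be $L$-quiet, and put $\delta=L^{-\kappa/4}$ and $a=a_t$. Rescale $D_t$ to unit size. Use the notation of \eqref{freeze} with $z'=z_t'$, and put $\Ga=\Ga_t/a$. By \eqref{lower} and \eqref{gamma}, $A/a\lesssim1/\delta$. So Lemma \ref{frozen} gives
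\begin{equation}\label{close}
\|\tilde u-\Ga\|_{W^{k,q}(W_t)}\lesssim\delta^2 .
\end{equation}
Together with \eqref{low}, this shows that $A_l\approx a$ for $|l-t|\le8$. Put
\[
\bar\eta_t=a_t^p+\sum_{|l-t|\le8}\eta_l\lesssim L^{-2}.
\]
Let $\EL(v)$ denote the Euler--Lagrange expression of $\int G(Jv)$.

\begin{lemma}\label{newton}
There is a smooth map $v_t$ on $D_{t-5}\setminus D_{t+5}$ with
\[
v_t-\Ga=O(\delta)\ \text{ and }\ \EL(v_t)=O(\bar\eta_t)\ \text{ in }C^\infty,\qquad\|\tilde u-v_t\|_{L^1}\lesssim\bar\eta_t .
\]
For $0\le j\le k$ and smooth $\Phi$ compactly supported in this annulus,
\begin{equation}\label{weakclose}
\Big|\int\big(\chi\tilde\sigma_j-G_j(Jv_t)\big)\cdot\Phi\Big|\lesssim a^{1-j/k}\,\bar\eta_t\,\|\Phi\|_{C^k}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\eta=\bar\eta_t$ and $\Psi_s(\lambda)=\lambda^2(1+\lambda)^{s-2}$. We use a bounded number of nested annuli between $D_{t-7}\setminus D_{t+7}$ and $D_{t-5}\setminus D_{t+5}$. Let $V'\Subset V$ be two of them. Let $v$ be smooth on $V$ with $v-\Ga=O(\delta)$ in $C^\infty$. Put $w=\tilde u-v$ and
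\[
\cE_v(V)=\int_V\Psi_q(|Jw|)+\chi\Psi_p(|\na^kw|).
\]
Let $h$ be the maximal function of $|Jw|1_V$. Since $q>1$, we have $\int\Psi_q(h)\lesssim\int_V\Psi_q(|Jw|)$. The balls $E_i$ meeting $V'$ have radius $O(\eta)$. For them Lemma \ref{hed} gives $[w]_{E_i}\lesssim1$, and
\begin{equation}\label{junk2}
\int_{V'}(1-\chi)(1+|Jw|)^q\lesssim\eta .
\end{equation}

\textbf{Step 1.} \emph{Pointwise bounds.} Let $M\ge1$ and $|w|_-=\sum_{j<k}|\na^jw|$. We claim that at almost every good point of $V'$,
\begin{gather}
|\tilde\sigma_j-G_j(Jv)-DG_j(Jv)Jw|\lesssim a^{1-j/k}\big(\Psi_p(|\na^kw|)+\Psi_q(h)+a^p\big),\label{P1}\\
(\tilde\sigma-DG(Jv))\cdot Jw\ge c\Psi_p(|\na^kw|)-C\delta\Psi_q(h)-Ca^p,\label{P2}
\end{gather}
and
\begin{multline}\label{P3}
\Psi_q(|w|_-)+\sum_{j'<j}|\tilde\sigma_j-G_j(Jv)||\na^{j'}w|\\
\lesssim M^p\min\{h,1\}|w|_-+M^{-\frac1{2k}}\Psi_q(h)+a^p .
\end{multline}

Suppose first that $h\le c_0$, where $c_0$ is a small constant. By (F3), $G$ is smooth along the segment from $Jv$ to $J\tilde u$, and the derivatives of $G_j$ are $O(a^{1-j/k})$ there. By (F2) and (F3), $D^2G[\xi,\xi]\ge c|\xi_k|^2-C\delta|\xi|^2$ on this segment. All three bounds follow from Taylor's formula and \eqref{freeze}.

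Suppose now that $h>c_0$. Lemma \ref{hed} gives
\[
|w|\lesssim1,\qquad\tilde g\lesssim h,\qquad\tilde g^p\lesssim|\na^kw|^p+h^q\lesssim\Psi_p(|\na^kw|)+\Psi_q(h).
\]
We get \eqref{P1} by bounding its three terms separately. For \eqref{P2}, use \eqref{freeze} to replace both $\tilde\sigma$ and $DG(Jv)$ by the derivative of the principal part. This costs $O(\delta\tilde g^p)$. Then use (F2), recalling that $|\na^kv|\approx1$ if $p\ne2$. The bound \eqref{P3} is clear if $h\le M$. If $h>M$, its left side is $O(h^{p-1/k})$, and $\ep\le\frac1{2k}$.

\textbf{Step 2.} \emph{A Caccioppoli inequality.} Let $s=2n/(2n-1)$. We claim that if $\int_V\Psi_q(|Jw|)\lesssim X\lesssim\delta^2$, then
\begin{equation}\label{cacc}
\cE_v(V')\lesssim\eta+\delta^{\frac1{4n^2}}X+\big(\delta^{\frac1{2n}}+\|\EL(v)\|_{L^\infty}\big)\|w\|_{W^{k-1,s}(V)} .
\end{equation}
Let $\phi$ be a cut-off function that equals $1$ on $V'$, and use Step 1 on its support. We have
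\begin{align*}
\int\phi\chi(\tilde\sigma-DG(Jv))\cdot Jw={}&\int\chi\tilde\sigma\cdot J(\phi w)+\int(1-\chi)DG(Jv)\cdot J(\phi w)\\
&-\int\EL(v)\cdot\phi w-\int\chi(\tilde\sigma-DG(Jv))\cdot[J,\phi]w .
\end{align*}
The first two terms on the right are $O(\eta)$, by Lemma \ref{exc}(d) and \eqref{junk2}. We use \eqref{P2} on the left and \eqref{P3} for the last term. The remaining parts of $\cE_v(V')$ are bounded by \eqref{P3} and \eqref{junk2}. Finally,
\[
\|\min\{h,1\}\|_{L^{2n}}\lesssim X^{\frac1{2n}}\lesssim\delta^{1/n}.
\]
The choice $M=\delta^{-1/(2np)}$ gives \eqref{cacc}.

\textbf{Step 3.} \emph{A Newton step.} Suppose that
\begin{equation}\label{ind}
\eta\lesssim X\lesssim\delta^2,\qquad\cE_v(V)\lesssim X,\qquad\EL(v)=O(X^{1/2})\ \text{ in }C^\infty .
\end{equation}
By \eqref{close} and \eqref{cacc}, this holds initially with $v=\Ga$ and $X=\delta^2$.

Let $\mathcal L$ be the linearization of $\EL$ at $v$. It is symmetric, coercive on $W_0^{k,2}(V)$, and has coefficients bounded in $C^\infty$. Put $\mathcal R=\EL(v)+\mathcal Lw$. By \eqref{P1}, \eqref{junk2} and Lemma \ref{exc}(d),
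\[
|\langle\mathcal R,\varphi\rangle|\lesssim X\|\varphi\|_{C^k}\qquad\text{for }\varphi\in C_c^k(V').
\]
Let $\phi\in C_c^\infty(V')$ equal $1$ on a slightly smaller annulus. By the Lax--Milgram lemma and interior elliptic estimates, $\phi\mathcal L^{-1}$ maps $W^{1-k,2n}(V)$ boundedly into $W^{k+1,2n}\subset C^k$. By duality, the formula
\[
\langle w',\varphi\rangle=\langle\mathcal R,\phi\mathcal L^{-1}\varphi\rangle
\]
defines a function $w'$ with $\mathcal Lw'=\phi\mathcal R$ and $\|w'\|_{W^{k-1,s}}\lesssim X$.

Put $v'=\tilde u-w'$. Where $\phi=1$ we have $\mathcal L(v'-v)=-\EL(v)$. Also $\|v'-v\|_{L^1}\lesssim X^{1/2}$. Hence, on a smaller annulus, $v'$ is smooth and $v'-v=O(X^{1/2})$ in $C^\infty$. Taylor's formula then gives
\begin{equation}\label{after}
\EL(v')=O(X)\ \text{ in }C^\infty,\qquad\|\tilde u-v'\|_{W^{k-1,s}}\lesssim X .
\end{equation}
We still have $\int\Psi_q(|Jw'|)\lesssim X$. So \eqref{cacc} shows that, on a still smaller annulus, $v'$ satisfies \eqref{ind} with $X$ replaced by $\delta^{1/(4n^2)}X+\eta$.

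Now $\eta\ge a^p\ge b^{2p}$, and $\delta$ is at most a fixed positive power of $b$. So we reach $X\approx\eta$ after a bounded number of steps. One more step gives $v_t$, by \eqref{after}. To prove \eqref{weakclose}, use \eqref{P1} and \eqref{junk2}, and integrate by parts in the linear term $\int DG_j(Jv_t)J(\tilde u-v_t)\cdot\Phi$.
\end{proof}

\subsection{The approximate Pohozaev identity}

\begin{lemma}\label{neck}
Let $t_1<t_2$ be $L_2$-quiet, and suppose that every integer in $[t_1,t_2]$ is $L_1$-quiet. Then
\[
|\mu_{t_1}|^*_{D_{t_1}}\le|\mu_{t_2}|^*_{D_{t_2}}+\La_1\nu(\zeta_{t_1,t_2})+C\,\mathrm{Err},
\]
where $\mathrm{Err}=\delta_2A^{p-1}+\delta_1\sum_{t=t_1}^{t_2}a_t^{p-1}\bar\eta_t$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{Gluing.} Apply Lemma \ref{newton} with $L=L_2$ at $t_1$ and $t_2$, and with $L=L_1$ in between. Put $U_t=z_t'+a_tv_t(2^t\,\cdot)$. Estimates near $S_t$ will be stated after rescaling it to unit size.

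We have $a_t\approx A_t\approx a_{t+1}$. The map $(U_t-U_{t+1})/a_t$ is $O(\bar\eta_t+\bar\eta_{t+1})$ in $L^1$ and bounded in $C^\infty$. So it is small in $C^k$. Subtracting the two Euler--Lagrange expressions, we see that it solves a linear elliptic system whose right side is $O(\bar\eta_t+\bar\eta_{t+1})$ in $C^\infty$. By interior estimates, it is itself $O(\bar\eta_t+\bar\eta_{t+1})$ in $C^\infty$ on $D_{t-2}\setminus D_{t+4}$.

On $D_{t_1}\setminus D_{t_2+1}$ define $U=\sum_{t=t_1}^{t_2}\phi_tU_t$, where
\[
\phi_{t_1}=1-\zeta_{t_1+1},\qquad\phi_t=\zeta_{t,t+1}\quad(t_1<t<t_2),\qquad\phi_{t_2}=\zeta_{t_2}.
\]
On $S_t\cup S_{t+1}$, the conclusions of Lemma \ref{newton} hold for $U$ in place of $U_t$, provided we add to $\bar\eta_t$ the values at the neighbouring indices. By \eqref{quiet}, these values are $O(\delta_2)$ near $t_1$ and $t_2$.

\textbf{Step 2.} \emph{The test function.} Put $H_t=H_t(U)$ and $N_t=(p'H_t)^{1/p'}$. By \eqref{Hgamma}, for $t_1\le t<t_2$ both $N_t$ and $N_{t+1}$ equal $a_t^{p-1}(1+O(\delta_1))$. At the two ends we have the better estimate
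\begin{equation}\label{ends}
N_t=|\mu_t|^*_{D_t}+O(\delta_2A^{p-1})\qquad(t=t_1,t_2).
\end{equation}
By the mean value theorem there are numbers $\lambda_t=(1+O(\delta_1))/a_t$ with
\[
N_t-N_{t+1}=\lambda_t(H_t-H_{t+1}).
\]
Define $\varphi=\sum_{t=t_1}^{t_2-1}\lambda_t\zeta_{t,t+1}\dot U$. The identity \eqref{poh} gives exactly
\begin{equation}\label{exact}
N_{t_1}-N_{t_2}=\int F_\xi(x_*,JU)\cdot J\varphi .
\end{equation}
Since $\dot\Ga_t=c_t$, on $S_t\cup S_{t+1}$ we have
\begin{equation}\label{phi}
\varphi=\zeta_{t_1,t_2}\,c_t/a_t+O(\delta_1)\quad\text{in }C^\infty .
\end{equation}

\textbf{Step 3.} \emph{Return to $u$.} Apply \eqref{weakclose} with $\Phi=\phi_t\na^j\varphi$. For $j=0$ we gain the factor $a_t\le\delta_1$. For $j\ge1$, \eqref{phi} gives $\|\Phi\|_{C^k}\lesssim\delta_1$, except when $t\in\{t_1,t_2-1,t_2\}$. For those $t$ we use $\|\Phi\|_{C^k}\lesssim1$ and $\bar\eta=O(\delta_2)$. Thus \eqref{exact} becomes
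\[
N_{t_1}-N_{t_2}=\int\chi\,\sigma\cdot J\varphi+O(\mathrm{Err}).
\]
By Lemma \ref{exc}(d), \eqref{charge} and \eqref{comm},
\[
\int\chi\,\sigma\cdot J\varphi=\sum_i\big(\varphi(y_i)\cdot\mu(\psi_i)+O(\rho_ib_i^{p-1})\big),
\]
where the sum is over the balls that meet $\supp\varphi$. These balls satisfy $\rho_i\lesssim\delta_1$ and $\sum_ib_i^{p-1}\lesssim\sum_ta_t^{p-1}\bar\eta_t$. If $E_i$ meets $S_t$, Lemma \ref{hed} gives $|u_{E_i}-z_t|\lesssim A$. Since $|c_t/a_t|_{x_*,z_t}=1$, \eqref{phi} yields
\[
|\varphi(y_i)|_{E_i}\le\inf_{E_i}\zeta_{t_1,t_2}+C\delta_1 .
\]
Lemma \ref{exc}(c) now gives $N_{t_1}-N_{t_2}\le\La_1\nu(\zeta_{t_1,t_2})+C\,\mathrm{Err}$. With \eqref{ends}, this proves the lemma.
\end{proof}

\subsection{Proof of Lemma \ref{key}}
There are $O(L_1^4)$ maximal intervals of $L_1$-quiet integers. Consider one that contains at least two $L_2$-quiet integers, and let $t_1$ and $t_2$ be the first and the last of them. Multiply the inequality of Lemma \ref{neck} by $\psi(0)$. We have $\psi=\psi(0)+O(2^{-t_1})$ on $D_{t_1}$, and $2^{-t_1}\le\delta_2$. So \eqref{upper} and \eqref{lower} give
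\begin{equation}\label{run}
Q_{t_1}\le Q_{t_2}+\La_1\nu(\psi\zeta_{t_1,t_2})+C\delta_2A^{p-1}+C\delta_1\sum_{t=t_1}^{t_2}a_t^{p-1}\bar\eta_t .
\end{equation}
Recall that $a_t^p\lesssim\nu(S_t)$, and that $A_l\approx a_t$ for $|l-t|\le8$. Summing over all quiet $t$, and using Lemma \ref{exc}(b) and \eqref{upper}, we find
\[
\sum_ta_t^{p-1}\bar\eta_t\lesssim A^{p-1}\nu(2B)+\sum_ib_i^{p-1}\lesssim A^{p-1}.
\]

Only $O(L_2^4)$ integers $t\in[0,T)$ lie in none of the intervals $[t_1,t_2)$. For these we use \eqref{step}. Adding these inequalities, all the inequalities \eqref{run}, and \eqref{last}, we obtain
\[
Q_0\le\La_1\nu(\psi)+\tfrac12b^{p-1+\gamma}+CA^{p-1}\big(L_2^4A^{\frac1{4n}}+L_1^4\delta_2+\delta_1\big).
\]
By the choice of $L_1$ and $L_2$, the bracket is $O(\delta_1)$. By \eqref{gamma}, $\delta_1A^{p-1}\le b^{p-1+2\gamma}$. This gives \eqref{goal} when $m_0$ is small. Lemma \ref{key}, and with it Theorem \ref{main}, is proved. \qed

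\section{A remaining open problem}\label{sec5}

We have not been able to remove (F3).

\begin{problem}
Does Theorem \ref{main} hold under {\rm(F1)} and {\rm(F2)} alone?
\end{problem}

Without (F3), the problem defining $f(c)$ still has a minimizer in $W^{k,p}$, but we do not know that it is smooth. The main obstacle is then Lemma \ref{newton}, where we linearize at the fundamental solution. The linearization is what makes the error linear in $\bar\eta_t$. An energy comparison alone would suggest an error $\bar\eta_t^{1/2}$, which need not be summable along a long chain of annuli.

Two other restrictions should be kept in mind. Condition (F2) involves all derivatives of order $k$, so for $p\ne2$ it excludes energies such as $\int|\Delta u|^p$. Also, the argument is confined to $n=kp$. It says nothing about the supercritical problem posed in \cite{GX}.

\appendix
\section{The structure assumptions in the geometric cases}

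\subsection*{Verification of (F3)}
In case (a) of Corollary \ref{cor1}, take $\Ga=c\log(1/|y|_x)$, where $|\cdot|_x$ is the metric at $x$. This has the required form, and its $k$-th radial derivative has no zeros. After a linear change of variables we may assume that $|\cdot|_x$ is Euclidean. The Euler--Lagrange expression of $\Ga$ is then invariant under rotations and homogeneous of degree $-n$. So it equals $e|y|^{-n}$ for some $e\in\R^d$. Its integral against $\zeta_{1,2}\,e$ is zero, since by scaling $\int DP(\na^k\Ga)\cdot\na^k(\zeta_te)$ does not depend on $t$. Hence $e=0$.

In case (b), $P$ is a positive definite quadratic form. On maps $\phi$ that are homogeneous of degree $0$ and have mean zero, $\int_{S^{n-1}}P(\na^k\phi)$ is equivalent to the squared norm of $W^{k,2}(S^{n-1})$. Indeed, the only polynomials that are homogeneous of degree $0$ are the constants. So the problem defining $f(c)$ has a unique minimizer of mean zero, and it depends continuously on $(x,z,c)$. Let $\Ga$ be the corresponding map. Its Euler--Lagrange expression is a distribution homogeneous of degree $-n$ on $\R^n\setminus\{0\}$ that annihilates every $\zeta_{1,2}\phi$. Therefore it vanishes. Linear elliptic regularity now gives (F3).

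\begin{proof}[Proof of Corollary \ref{cor1}]
We remove the constraint by a reflection, as in Hamilton \cite{Ham}. Let $\Pi$ be the nearest point projection onto $\cN$ in a tubular neighbourhood, and let $\iota(z)=2\Pi(z)-z$. Write $I(u)=\int F(x,Ju)$. That $u$ is critical in $W^{k,p}(\Omega,\cN)$ means that $dI(u)[D\Pi(u)\varphi]=0$ for all $\varphi\in C_c^\infty(\Omega,\R^d)$.

Put $\tilde I(u)=I(u)+I(\iota\circ u)$. By the chain rule, the Lagrangian of $\tilde I$ satisfies (F1) and has principal part
\[
P_{x,z}(\xi_k)+P_{x,\iota(z)}(D\iota(z)\xi_k).
\]
So it inherits (F2) and condition (a) or (b), and it satisfies (F3). Since $\iota\circ u=u$,
\[
d\tilde I(u)[\varphi]=dI(u)[\varphi+D\iota(u)\varphi]=2\,dI(u)[D\Pi(u)\varphi]=0 .
\]
Thus $u$ is an unconstrained critical point of $\tilde I$, and Theorem \ref{main} applies.
\end{proof}

The chain rule also preserves bounds of the form \eqref{err}. So the same proof works if we add to $F$ a term whose derivative in $\xi_j$ is $O((1+\langle\xi\rangle)^{p-j/k-\tau})$ for each $j$.

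\begin{proof}[Proof of Corollary \ref{cor2}]
Extend the second fundamental form of $\cN$ smoothly to a neighbourhood, and work in a chart of $M$. Give $\xi_j$ the weight $j$. Each of the two integrands has the form
\[
|\xi_k+T(x,\xi)+T'(x,\xi)|_x^p\;\varrho(x),
\]
where $\varrho$ is the volume density. Here $T$ and $T'$ are polynomials in $\xi_1,\dots,\xi_{k-1}$ with coefficients smooth in $(x,\xi_0)$. The terms of $T$ have weight $k$, and those of $T'$ have smaller weight.

The function $F=|\xi_k+T|_x^p\,\varrho$ satisfies (F1), (F2) and condition (a) of Corollary \ref{cor1}. The contribution of $T'$ satisfies \eqref{err} with $\tau=\min\{1,p-1\}/k$. The preceding proof therefore applies.
\end{proof}

\end{document}
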